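# Dry points form in finite time for the Serre–Green–Naghdi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional Serre–Green–Naghdi equations, with flat bottom and without forcing or surface tension, are not globally well posed. There are smooth, compactly supported perturbations of the rest state, with positive depth and arbitrarily small energy, for which the depth reaches zero in finite time. The proof treats the equations as an ordinary differential equation in Lagrangian variables and constructs a cascade of pressure pulses.

## 1. Introduction

The Serre–Green–Naghdi equations are the standard fully nonlinear, weakly dispersive model of shallow water (see the survey [12]). For the depth $h>0$ and the velocity $u$ they read

$$
h_t+(hu)_x=0,\qquad (hu)_t+\Big(hu^2+\tfrac g2h^2-\tfrac13h^3(u_{xt}+uu_{xx}-u_x^2)\Big)_x=0. \tag{SGN}
$$

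They conserve the energy $\int \big(\tfrac12hu^2+\tfrac16h^3u_x^2+\tfrac g2(h-1)^2\big)dx$. It has been an open question whether every smooth solution with positive initial depth is global. The question is studied numerically in [5] and is raised again in [17].

**Previous results.**

- Local well-posedness was proved by Li [13], Alvarez-Samaniego and Lannes [1], and Israwi [10]. Inci [9] extended it to $(h-1,u)\in H^s\times H^{s+1}$ with $s>1/2$.
- Bae and Granero-Belinchón [2] proved breakdown for data whose depth *already vanishes* at a point, assuming that a smooth solution with such data exists.
- Guelmame [7, 8] proved blow-up when surface tension is added or the dispersion is modified. Liu, Pego and Pu [14] did so for a regularized Saint-Venant system. These proofs use steepening along acoustic characteristics, which (SGN) does not have.

To our knowledge, no singularity was known for (SGN) itself from data of positive depth. We prove that such singularities occur.

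**Theorem.** *For every $\delta>0$ there are data with $h_0-1,\ u_0\in C_c^\infty(\mathbb R)$, $\min h_0>0$ and energy less than $\delta$, whose smooth solution of (SGN) has lifespan $T<\delta$. Along some particle path $x_*(t)$,*

$$h(t,x_*(t))\le C(T-t)\qquad(0\le t<T).$$

*In particular $\int_0^T\|u_x\|_{L^\infty}dt=\infty$. There are also smooth periodic data of positive depth, with any prescribed period, that break down in the same way.*

Our data have steep gradients and are not close to the rest state in $L^\infty$. We make no claim about the stability or the profile of the singularity.

**Method.** Tığlay [16], following Ebin and Marsden [6], observed that a compressible fluid system with a smoothing nonlocal force becomes an ODE in a Banach space in Lagrangian variables. Inci [9] used the same idea for the local theory of (SGN). We use it to design solutions.

In mass coordinates, each fluid column obeys $h_{tt}=p/h^2-1$. It moves like a ball that falls under gravity and is kicked upward by the pressure $p$.

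1. Pressure pulses at times $-2^{-k}$ can juggle a column at ever smaller heights. This motion is unstable, with superexponential amplification in $k$.
2. Neighbouring columns can therefore be sent on very different flights by changes of the data that are summable in every $C^r$ norm.
3. Some of these columns, the *walls*, fly high. Others, the *drops*, land at prescribed later times. A landing drop spreads and pushes a wall outward, and the reaction is one of the pulses needed in step 1.

The strategy of seeding infinitely many layers, each amplified by earlier ones, is that of Córdoba and Martínez-Zoroa [3] and of its unforced descendants such as [18]. We use no results from those papers.

**Conventions.** We fix a small $\kappa>0$, then a small $\epsilon\ll\kappa$, then a large integer $L$. Put

$$\theta=2^{1-L},\qquad n=3L,\qquad \tau_k=2^{-k},\qquad t_k=-\tau_k,\qquad J_k=[t_k,\ t_k+\kappa\tau_k^2].$$

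All indices satisfy $k\ge L$, so $\tau_k\le\theta\le\kappa$. Constants $C,c$ and $O(\cdot)$ are absolute unless a dependence is indicated. The symbol $o(1)$ refers to $L\to\infty$ with $\kappa,\epsilon$ fixed, uniformly in everything else. The initial time will be $t_n$, and breakdown will occur by time $0$.

## 2. The Lagrangian ODE

Multiply $t,x,u$ by $\sqrt{3g/2},\sqrt3,\sqrt{2/g}$ respectively. The momentum flux becomes $hu^2+p$ with $p=h^2(1+\ddot h)$, where a dot is the material derivative. In the mass coordinate $y$, defined by $dy=h\,dx-hu\,dt$, the equations are $(1/h)_t=u_y$ and $u_t=-p_y$. Eliminating $u$ gives

$$
h_t=w,\qquad w_t=\frac p{h^2}-1,\qquad -p_{yy}+\frac p{h^4}=S:=\frac1{h^2}+\frac{2w^2}{h^3}. \tag{2.1}
$$

We take $y\in\mathbb R$ or $y\in\mathbb R/2\mathbb Z$, with $h,w$ even. Given a solution of (2.1), put

$$x=\int_0^y h^{-1}dy',\qquad u=x_t=-\int_0^y wh^{-2}dy'.$$

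Since $(1/h)_{tt}=-p_{yy}$, we recover $u_t=-p_y$. For every constant $\beta$ it follows that

$$
\partial_t\Big(\tfrac12(u-\beta)^2+\tfrac12w^2+h\Big)=-\partial_y\big((u-\beta)p\big). \tag{2.2}
$$

On the line our data will have $(h,w,u)=(1,0,0)$ for $|y|\ge1$. On the circle they will have $u(1)=0$, which persists because $p_y(1)=0$. In both cases smooth solutions of (2.1) give smooth solutions of (SGN). The conserved energy is a constant multiple of

$$\mathcal E=\int\Big(\tfrac12u^2+\tfrac12w^2+\frac{(h-1)^2}h\Big)dy .$$

Let $\mathcal X=L^2\cap C_0$ on the line, and let $\mathcal X$ be the continuous functions on the circle.

**Lemma 1.** *System (2.1) is locally well posed for $(h-1,w)\in\mathcal X^2$ with $h>0$, and $p>0$. For data as above:*

*(a) If the data are $C^r$, then $(h,w)$ is continuous in time with values in $C^r$, and $p$ with values in $C^{r+2}$, throughout the lifespan. For smooth data, $(h-1,u)$ stays in every Sobolev space.*

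*(b) While $h\ge\eta>0$, we have $p\le C(\eta,\mathcal E)$. The solution continues as long as $h$ stays bounded away from zero.*

*Proof.* The operator $-\partial_y^2+h^{-4}$ has a positive Green function, dominated by that of $-\partial_y^2+\inf h^{-4}$. Its inverse is bounded on $\mathcal X$, gains two derivatives, and depends smoothly on $h$. Since

$$p-1=(-\partial_y^2+h^{-4})^{-1}(S-h^{-4}),$$

system (2.1) is a smooth ODE on an open subset of $\mathcal X^2$. Also $p>0$ because $S>0$.

If $(h,w)$ is $C^{r-1}$, then $p$ is $C^{r+1}$, and the first two equations propagate $C^r$ regularity as ODEs with parameter $y$. Induction gives (a). The same induction applies to the $L^2$ norms of derivatives.

For (b), on each unit interval we have $\int S\le C(\eta,\mathcal E)$ and $\int h\le\mathcal E+2$. Jensen's inequality gives $\int h^{-4}\ge(\mathcal E+2)^{-4}$. If $\Pi=\sup p>1$, the supremum is attained at some $y_0$, and

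$$p(y)=\Pi+\int_{y_0}^y(y-y')(ph^{-4}-S)\,dy'.$$

Hence $p\ge\Pi-C'$ on $[y_0,y_0+2]$, with $C'=C'(\eta,\mathcal E)$. The inequality $p(y_0+2)\le\Pi$ then gives $(\Pi-C')(\mathcal E+2)^{-4}\le C'$.

Thus $p$ is bounded, and so are $h$ and $w$ on bounded time intervals. The $L^2$ norm of $(h-1,w)$ then obeys a linear Gronwall inequality. ∎

**Lemma 2.** *Suppose that at some time $\int_0^Yh^{-4}dy\le Q/M$, where $M\le Y\le2M$. Then*

$$p\le e^{2Q}p(0)\ \text{ on }[0,Y],\qquad |p_y|/p\le (Q+2)/M\ \text{ on }[0,Y-M/2].$$

*If also $h\le1$ on $[Y-M,Y]$, then $p\ge c_QM^2$ on $[0,Y-M/2]$.*

*Proof.* The function $q=p_y/p$ satisfies $q(0)=0$ and $q'=h^{-4}-q^2-S/p$. So $q\le Q/M$, which gives the first bound.

The function $\tilde q=q+\int_y^Yh^{-4}$ satisfies $\tilde q'\le-\tilde q^2$ wherever it is negative. It is finite up to $Y$, so $\tilde q(y)\ge-1/(Y-y)$. This gives the second bound.

Finally, integrate the equation for $q$ over $[Y-M,Y-M/2]$, where $S\ge1$. We get $\int p^{-1}\le(3Q+4)/M$ on this interval, so $p\ge c_QM^2$ at one of its points. The second bound extends this to $[0,Y-M/2]$. ∎

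**Lemma 3.** *Let $0<\alpha<1$. Suppose $h''=P/h^2-1$ on a time interval, with $P\ge10\alpha$, $h'\ge-1$, and initially $h>2\alpha$. Then $h>\alpha$ throughout.*

*Proof.* Suppose $h$ first equals $\alpha$ at time $t$. Since $h'\ge-1$, the time interval contains $[t-\alpha,t]$, and $h\le2\alpha$ there. Then $h'(t)\ge-1+\frac{10}4-\alpha>0$, a contradiction. ∎

## 3. Juggling one column

A nonnegative integrable function $P(t)$ is **admissible up to $t_k$** if, for $L\le i<k$,

$$
\tfrac12\tau_i^7\le\int_{J_i}P\le3\tau_i^7,\qquad \int_{[t_i,t_{i+1}]\setminus J_i}P\le\kappa\tau_i^7. \tag{3.1}
$$

For such $P$ we consider three types of the boundary value problem

$$
H''=P/H^2-1,\qquad H(t_L)=\tau_L^3,\qquad H(t_k)=\zeta. \tag{3.2}
$$

The index $j$ below marks the last strong kick.

- **(J)** Juggling: $k\ge2L$, $j=k-1$, and $\zeta\in[\tau_k^3/3,\,3\tau_k^3]$.
- **(D)** Drop: $k\ge3L$, $j=k-L$, and $\zeta=\tau_k^3$.
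- **(W)** Wall: $k\ge3L$, $j=k-L$, and $\zeta=\tau_j^2$.

Define nodes $s_i=t_i$ for $L\le i\le j$, and $s_{j+1}=t_k$. The interval $K_i=[s_i,s_{i+1}]$ has length $\Delta_i\in[\tau_i/2,\tau_i]$. On $K_i$ put

$$b(t)=\tfrac12(t-s_i)(s_{i+1}-t),\qquad B(t)=|t|^3+b(t).$$

Call a solution of (3.2) **regular** if $H\ge B/10$ everywhere and $H\le10\tau_i^3$ on $J_i$ for $L\le i\le j$.

**Proposition 4.** *Each of these problems has a unique regular solution. It depends smoothly on $(P,\zeta)\in L^1\times\mathbb R$ and has the following properties.*

*(i) For $L\le i\le j$, we have $0.4\le H(t_i)/\tau_i^3\le2.5$. On $K_i$, we have $|H'|\le C\tau_i$ and $H\le C\tau_i^2$.*

*(ii) In case (D), $H'(t_k)=-\tau_k/\theta+O(\tau_k)$. In case (W), $H'(t_k)=\tau_k/\theta+O(\tau_k)$, and $H\ge\tau_j^2/4$ on $[t_{j+1},t_k]$.*

*(iii) Let $m\ge0$, and suppose that*

$$z''+2PH^{-3}z=f,\quad z(t_L)=0,\quad |z(t_k)|\le F\tau_k^{-m},\quad \int_{t_L}^t|f|\le F|t|^{-m}\ \ (t\le t_k).$$

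*Then $|z|+|z'|\le C_{m,L}F|t|^{-m-2}$, with a constant independent of $k$.*

Part (iii), which holds for every $m$, is the form in which we use superexponential amplification.

*Proof.* **Step 0: integral bounds.** On $K_i$ let $\lambda^+=(t-s_i)/\Delta_i$ and $\lambda^-=1-\lambda^+$. Let $\Gamma(t,s)\ge0$ be the Dirichlet Green function of $-\partial_t^2$ on $K_i$, so that $\Gamma(s,s)=\Delta_i\lambda^+\lambda^-=2b/\Delta_i$. We claim that

$$
\int_{J_i}\frac P{B^2}\le C\tau_i,\qquad \int_{K_i\setminus J_i}\frac P{B^2}\le C\kappa\tau_i,\qquad \int_{K_i}\Gamma(s,s)\frac P{B^3}\,ds\le C\kappa. \tag{3.3}
$$

On $[t_i,t_{i+1}]$, the first two bounds follow from $B\ge\tau_i^3/8$. In cases (D) and (W), the interval $K_j$ also contains $[t_{j+1},t_k]$. There $B\ge c\tau_j\tau_l$ on $[t_l,t_{l+1}]$ for $j<l\le k-2$, and $B\ge\tau_k^3$ on $[t_{k-1},t_k]$. Since $\tau_j^2\le\tau_k$,

$$
\int_{t_{j+1}}^{t_k}P/B^2\le C(\tau_j^3+\tau_k)\le C\tau_k\le C\kappa\tau_j. \tag{3.4}
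$$

For the third bound in (3.3), use $\Gamma(s,s)\le\kappa\tau_i^2$ on $J_i$, and $\Gamma(s,s)\le4B/\tau_i$ elsewhere.

For $0\le a\le CP/B^3$, put $\mathcal T_a\varphi(t)=\int_{K_i}\Gamma(t,s)a(s)\varphi(s)\,ds$. Every nonnegative concave $\varphi$ satisfies $\Gamma(t,s)\varphi(s)\le\Gamma(s,s)\varphi(t)$. For such $\varphi$, therefore,

$$
0\le\mathcal T_a\varphi\le C\kappa\varphi. \tag{3.5}
$$

Let $\Lambda_i$ be the piecewise linear hat function of the node $s_i$, for $L<i\le j$. Writing $z_i=z(s_i)$, we have for any $z$ with $z''\in L^1$

$$
\int\Lambda_iz''=\frac{z_{i+1}-z_i}{\Delta_i}-\frac{z_i-z_{i-1}}{\Delta_{i-1}}. \tag{3.6}
$$

**Step 1: bounds for regular solutions.** By (3.3), $\int_{K_i}|H''|\le C\tau_i$. The endpoint values on $K_i$ are $O(\tau_i^2)$. Hence $|H'|\le C\tau_i$ and $H\le C\tau_i^2$ on $K_i$, and $H=(1+O(\kappa))H(t_i)$ on $J_i$.

Apply (3.6) to $H$ and use (3.3). This gives

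$$H(t_i)^{-2}\int_{J_i}P=(\gamma_i+O(\kappa))\tau_i\qquad(L<i\le j).$$

Here $\gamma_i=3/4$, except that $\gamma_j=1$ in case (D) and $\gamma_j=2$ in case (W). By (3.1), $H(t_i)/\tau_i^3$ lies in $[\frac12-C\kappa,\,2+C\kappa]$. This proves (i).

Let $\ell$ be the linear interpolant of the nodal values of $H$. By convexity, $\ell\ge|t|^3/3$. We have $H=\ell+b-\mathcal T_aH$ with $a=P/H^3$. So $H\le\ell+b$, and (3.5) yields

$$H\ge(1-C\kappa)(\ell+b)\ge B/4.$$

Thus both inequalities in the definition of regularity hold with room to spare. We also obtain the lower bound in (ii), since $\lambda^+\ge1/2$ on $[t_{j+1},t_k]$.

In cases (D) and (W),

$$H'(t_k)=\frac{\zeta-H(t_j)}{\Delta_j}-\frac{\Delta_j}2+\int_{K_j}\lambda^+\frac P{H^2}.$$

On $[t_j,t_{j+1}]$ we have $\lambda^+\le CB/\tau_j^2$ and $\int P/B\le C\tau_j^4$. With (3.4), the last integral is therefore $O(\tau_k)$. Since $\Delta_j=\tau_j-\tau_k$ and $\tau_j/2=\tau_k/\theta$, this proves (ii).

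**Step 2: the linear problem.** We prove (iii) for $z''+az=f$, assuming only that

$$0\le a\le CP/B^3,\qquad \int_{J_i}a\ge c\tau_i^{-2}\quad(L<i\le j).$$

These conditions hold for $a=2P/H^3$ when $H$ is regular. On $K_i$,

$$z=z_i\lambda^-+z_{i+1}\lambda^++\mathcal T_az-\int\Gamma(\cdot,s)f(s)\,ds.$$

By (3.5), the Neumann series gives

$$z=z_i\varphi^-+z_{i+1}\varphi^++\rho,\qquad \lambda^\pm\le\varphi^\pm\le2\lambda^\pm,\qquad|\rho|\le2\|f\|_{L^1(K_i)}.$$

Insert this into (3.6). The coefficient of $z_i$ has size at least $\int\Lambda_i^2a-C/\tau_i\ge c\tau_i^{-2}$. The coefficients of $z_{i\pm1}$ have size at most $C/\tau_i$, by the last bound in (3.3). Also $\int\Lambda_ia\le C_L\tau_i^{-2}$. Therefore

$$|z_i|\le C\tau_i\big(|z_{i-1}|+|z_{i+1}|\big)+C_{m,L}F\tau_i^{-m}.$$

Choose $i_m$ so that $C\tau_i(1+2^m)\le\frac12$ for $i\ge i_m$, and let $\omega_i=2^{m\max(i,i_m)}$. Since $2C\tau_L\le\frac12$, we have $C\tau_i(\omega_{i-1}+\omega_{i+1})\le\omega_i/2$ for every $i$. Together with the boundary conditions, this gives $\max_i|z_i|/\omega_i\le C_{m,L}F$.

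Hence $|z|\le C_{m,L}F|t|^{-m}$. To bound $z'$, use the mean value theorem on $K_L$ and integrate the equation, noting that $\int_{t_L}^ta\le C|t|^{-2}$.

**Step 3: uniqueness and existence.** The difference of two regular solutions solves the homogeneous problem of Step 2 with $a=P(H_1+H_2)/(H_1H_2)^2$, so it vanishes. Step 2 also shows that the shooting map $H'(t_L)\mapsto H(t_k)$ has nonzero derivative at a regular solution. The implicit function theorem then gives local solvability and smooth dependence.

Steps 0–2 use the lower bound in (3.1) only for $L<i\le j$. Enlarge the set of admissible $P$ by dropping the other lower bounds. The enlarged set is convex. Its subset for which a regular solution exists is open, by Step 1 and the implicit function theorem. It is closed by the Arzelà–Ascoli theorem. It remains to show that it is nonempty.

Take the continuous function with the prescribed boundary values that equals $\tau_i^3$ at the midpoint of each $J_i$, $L<i\le j$, and has second derivative $-1$ elsewhere. Its derivative jumps by $(\gamma_i+O(\kappa))\tau_i$ at these midpoints. Spread each jump uniformly over $J_i$, which changes nothing outside $J_i$, and call the result $H$.

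Then $H=(1+O(\kappa))\tau_i^3$ on $J_i$. Since $\Gamma(t,s)\le\kappa\tau_i^2\lambda^-(t)$ for $s\in J_i$, we also have $H\ge(1-C\kappa)\ell+b$. So $H$ is a regular solution for $P=H^2(H''+1)$, and this $P$ lies in the enlarged set. ∎

## 4. The fixed point problem

### Walls, drops and seams

For $k\ge n$ put

$$M_k=\tau_k^6,\qquad\nu_k=\tau_k^{200},\qquad Y_k=\sum_{i\ge k}(M_i+\theta^2M_i+2\nu_i),\qquad X_k=Y_k-M_k.$$

Then $Y_k\le2M_k$. Fix a large integer $N$. For $n\le k<N$ define

- the **wall** $A_k=[X_k,Y_k]$, of mass $M_k$;
- the **gap** $G_k=[Y_{k+1},X_k]$;
- the **drop** $D_k=[Y_{k+1}+\nu_k,\ X_k-\nu_k]\subset G_k$, of mass $\theta^2M_k$.

The two remaining intervals of $G_k$ are the **seams** of index $k$. The innermost wall is $A_N=[0,Y_N]$.

Let $y\mapsto P(\cdot,y)\in L^1(t_L,0)$ be continuous on $[0,Y_n]$. Call $P$ an **admissible field** if $P(\cdot,y)$ is admissible up to $t_k$ whenever $y\le Y_k$ and $n\le k\le N$. We assign a trajectory $H(\cdot,y)$ to each $y$.

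On $A_k$ take the solution of type (W), and on $D_k$ the solution of type (D), both with terminal time $t_k$.

For the seams we use Seeley's theorem [15]: there is a linear extension operator from $[-1,0]$ to $[-1,1]$ that is bounded on $C^r$ for every $r\ge0$. On $A_{k+1}\cup D_k\cup A_k$, the function

$$\xi(y)=H(t_{k-L},y)/\tau_{k-L}^3$$

takes values in $[0.4,2.5]$. Extend it into each seam of index $k$ from both sides, using Seeley's operator rescaled to length $\nu_k$. Blend the two extensions with a fixed cutoff rescaled to the same length. Then compose with a fixed smooth map $\mathbb R\to[\frac13,3]$ that is the identity on $[0.4,2.5]$. On the seam, let $H(\cdot,y)$ be the solution of type (J) with terminal time $t_{k-L}$ and terminal value $\tau_{k-L}^3\xi(y)$.

Set

$$\Psi[P](y)=H_t(t_L,y).$$

By uniqueness, $H|_{[t_L,t_{k-L}]}$ is the type (J) solution with terminal value $\tau_{k-L}^3\xi(y)$ on the whole interval $A_{k+1}\cup G_k\cup A_k$. Consequently $\Psi[P]$ is $C^r$ whenever $y\mapsto P(\cdot,y)$ is $C^r$. Moreover $\Psi$ is continuous in the uniform norms, and $|\Psi[P]|\le C\tau_L<\frac12$.

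### Initial data

Let $J_k^+$ be the second half of $J_k$. The reference pressure

$$P_0(t)=|t|^8+\sum_{k\ge L}2\kappa^{-1}\tau_k^5\,\mathbf 1_{J_k^+}(t)$$

has pulses of integral $\tau_k^7$ and satisfies (3.1) strictly. The function $\Psi[P_0]$ is constant on $A_n$. Let $\mathcal V$ be the affine space of continuous functions on $[0,Y_n]$ that equal this constant on $A_n$.

To each $v\in\mathcal V$ with $\|v\|_\infty\le\frac12$ we assign even data at time $t_n$, in three pieces.

1. On $[0,Y_n]$, solve $h_{tt}=P_0/h^2-1$ from $(h,w)(t_L)=(\tau_L^3,v(y))$ up to time $t_n$. Lemma 3 gives $h>\tau_n^{13}$.

2. Put $X_{n-1}=Y_n+\nu_n$ and $G_{n-1}=[Y_n,X_{n-1}]$. On $G_{n-1}$, join the constant values on $A_n$ smoothly to $(1,0)$, independently of $v$ and $N$, so that
$$\nu_n^{1/2}\le h\le1,\qquad|w|\le1,\qquad-\int_{G_{n-1}}\frac w{h^2}=\theta,\qquad\int_{G_{n-1}}\frac{|w|}{h^2}\le2\theta.$$
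To do this, first cut off $w$, then lower $h$ to $\nu_n^{1/2}$, then insert a negative bump in $w$, and finally raise $h$ to $1$.

3. Beyond $X_{n-1}$ (up to $y=1$ on the circle), put $h=1$ and $w=u(t_n,X_{n-1})\psi(y)$. Here $\psi\in C_c^\infty(\frac12,1)$ is fixed and $\int\psi=1$. This makes $u(t_n,1)=0$.

The data depend continuously on $v$, and they are $C^r$ if the even extension of $v$ is. Solve (2.1) for $t\ge t_n$. For $\sigma$ within the lifespan, put

$$P_{\sigma,v}(t,y)=\begin{cases}p(t,y),&t_n\le t\le\sigma,\\ P_0(t),&\text{otherwise.}\end{cases}$$

### The map

Let $\eta_N=3\tau_{N-L}^3$. Let $\mathcal O$ be the set of $(\sigma,v)\in[t_n,t_{N-L}]\times\mathcal V$ such that

- $\|v\|_\infty<\frac12$;
- the solution exists on $[t_n,\sigma]$, with $\min h>\eta_N$ there;
- $P_{\sigma,v}$ is an admissible field, with strict inequalities in (3.1).

This set is bounded and relatively open. By Lemma 1, on its closure the solution still exists on $[t_n,\sigma]$, all these inequalities hold weakly, and $p,p_y$ are bounded by constants depending on $N$. Hence

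$$\Phi(\sigma,v)=\Psi[P_{\sigma,v}]$$

is a continuous map $\overline{\mathcal O}\to\mathcal V$. By Proposition 4(iii) its image is bounded in $C^1$, so it is compact. A **fixed point** is a pair $(\sigma,v)\in\overline{\mathcal O}$ with $v=\Phi(\sigma,v)$.

**Proposition 5.** *At every fixed point, $P_{\sigma,v}$ is an admissible field with strict inequalities.*

**Proposition 6.** *At every fixed point, the even extension of $v$ is smooth. Each of its $C^r$ norms is bounded independently of $N$ and of the fixed point.*

## 5. The fluid generates the pulses

We prove Proposition 5. At a fixed point, $h(\cdot,y)$ and $H(\cdot,y)$ solve the same initial value problem from time $t_L$. So they agree for $t\le\sigma$ wherever $H$ is defined. Also $w\ge-1$ on $[0,Y_n]$, because $w_t\ge-1$. All times in this section are at most $\sigma$.

### Step 1: the inner region is almost rigid

We claim that, for $k\ge n-1$ and $t\in[t_k,t_{k+1}]$ with $t\ge t_n$,

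$$
\int_0^{Y_{k+1}}h^{-4}dy\le\frac1{M_k},\qquad \sup_{[0,Y_{k+1}]}|u|\le\int_0^{Y_{k+1}}\frac{|w|}{h^2}dy\le C\theta\tau_k. \tag{5.1}
$$

We also claim that on the seams of index $i$, for $t\le t_i$,

$$
h>\tau_i^{13},\qquad h+|w|\le C\tau_i^{-26}. \tag{5.2}
$$

Consider first the walls and drops of index $i>k$. Proposition 4 gives $h\ge c\tau_k^3$ and $|w|\le C\tau_k/\theta$ on all of them. On the walls with $i<k+L$ it gives $h\ge\tau_k^2$. The remaining walls and all the drops have total mass at most $C\theta^2M_k$. So walls and drops contribute at most

$$C(\theta^2+\tau_k^4)/M_k\qquad\text{and}\qquad C(\theta\tau_k+\tau_k^3/\theta)$$

to the two integrals in (5.1). These are small enough, since $\tau_k\le\theta$.

For the seams we use a continuity argument. Up to time $t_n$, the first bound in (5.2) follows from Lemma 3. As long as it holds weakly, the second follows from $\int P_{\sigma,v}\,dt\le1$. A seam of index $i$ then contributes at most $\tau_i^{50}$ to the integral of each of

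$$h^{-4},\quad h^{-1},\quad |w|h^{-2},\quad S,\quad w^2+h.$$

So (5.1) holds. Lemma 2, with $Y=Y_{k+1}$ and $M=M_{k+1}$, now gives $p\ge c\tau_{k+1}^{12}$ on $[0,X_{k+1}]$. Thus the pressure on a seam of index $i$ has been at least $c\tau_i^{12}\ge10\tau_i^{13}$ at all the times in question. Lemma 3 restores the strict inequality in (5.2). This proves both claims.

Since $p_y=-u_t$, estimate (5.1) implies

$$
\Big|\int_{t'}^{t''}\big(p(t,y)-p(t,Y_{k+1})\big)dt\Big|\le C\theta\tau_k^7 \tag{5.3}
$$

for $k\ge n$, $0\le y\le Y_{k+1}$ and $t',t''\in[t_k,t_{k+1}]$.

### Step 2: the impact of a drop

Let $\sigma'\in[t_n,\sigma]$ be the largest time such that

$$
\int_{t_n}^{\sigma'}p(t,X_{n-1})\,dt\le\tau_n,\qquad \int_{t_k}^{\sigma'}p(t,Y_k)\,dt\le\epsilon\tau_k^7\quad\text{whenever }t_n\le t_k\le\sigma'. \tag{5.4}
$$

We work up to time $\sigma'$, and show in Step 3 that $\sigma'=\sigma$.

Fix $k$ with $t_n\le t_k\le\sigma'$. Write $\tau=\tau_k$, $M=M_k$ and $V=\tau/\theta$. Let $U_k(t)$ be the mean of $u$ over $A_k$, so that

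$$
MU_k'=p(X_k)-p(Y_k). \tag{5.5}
$$

By Proposition 4(ii) and $w_t\ge-1$, we have $w>0$ on $A_k$ for all $t\ge t_k$. Hence, for these times,

$$
h\ge4V^2\ \text{ on }A_k,\qquad u(Y_k)\le U_k\le u(X_k). \tag{5.6}
$$

On $D_k$ at time $t_k$ we have $h=\tau^3$ and $w=-V+O(\tau)$. Let bars denote values at the midpoint of $D_k$. Let $t_k^*\le\sigma'$ be the largest time such that, on $[t_k,t_k^*]$,

- (a) $\bar w\le-\epsilon V$;
- (b) $|h-\bar h|\le\bar h/2$ and $|w-\bar w|\le\epsilon V/2$ on $D_k$;
- (c) $\bar h^2\ge\epsilon^2\theta\tau^6$;
- (d) $h\ge\tau^{13}$ on the seams of index $k$.

All four hold strictly at $t_k$. By (a) and positivity of $\bar h$,

$$
t_k^*-t_k\le\theta\tau^2/\epsilon<\kappa\tau^2/2, \tag{5.7}
$$

so $t_k^*$ lies in the first half of $J_k$. We show that (b), (c) and (d) remain strict on $[t_k,t_k^*]$.

*Condition (d).* By (5.1), (5.6) and (b)–(d), we have $\int_0^{Y_k}h^{-4}\le C_\epsilon/M$. Lemma 2 gives

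$$
p\le C_\epsilon\,p(t,0)\ \text{ on }[0,Y_k],\qquad \Big|\frac{p(t,y)}{p(t,y')}-1\Big|\le C_\epsilon\theta^2\quad(y,y'\in G_k). \tag{5.8}
$$

By admissibility, $\int_{t_k}^{t_k^*}p\,dt\le3\tau^7$ on $[0,Y_{k+1}]$. So this integral is at most $C_\epsilon\tau^7$ on $[0,Y_k]$.

On $A_k$ it follows that $0<w\le2V$, $h\le1$ and $|u-U_k|\le\tau^3$. On the seams of index $k$, the second bound in (5.2) persists. Lemma 2 also gives $p\ge c_\epsilon\tau^{12}$ on $G_k$, so (d) is strict by Lemma 3.

*Condition (c).* Integrating $u_y=-w/h^2$ and using (5.1), we get

$$
U_k=\int_{D_k}\frac{|w|}{h^2}dy+O(\theta\tau),\qquad |u|\le U_k+C\theta\tau\ \text{ on }G_k. \tag{5.9}
$$

In particular $U_k(t_k)=O(\theta\tau)$. By (5.4), (5.5) and (5.8),

$$
MU_k(t)=\int_{t_k}^tp(s,Y_{k+1})\,ds+O(\epsilon\tau^7). \tag{5.10}
$$

Thus $U_k\le4\tau$. Now (a), (b) and (5.9) give $\theta^2M\epsilon V/(8\bar h^2)\le5\tau$. That is, $\bar h^2\ge\epsilon\theta\tau^6/40$, so (c) is strict.

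*Condition (b).* For $y\in D_k$ let $z=h-\bar h$. Then $z(t_k)=0$ and $|z'(t_k)|\le C\tau$. Put $\mu=\bar w'+1=\bar p/\bar h^2>0$, so that $\int_{t_k}^{t_k^*}\mu\le2V$. By (5.8),

$$|z''|=\mu\,\Big|\frac{p\,\bar h^2}{\bar p\,h^2}-1\Big|\le\mu\Big(C\frac{|z|}{\bar h}+C_\epsilon\theta^2\Big).$$

By (a), $\bar h(s)\ge\epsilon V(t-s)$ for $s\le t\le t_k^*$. Integrating twice and using (5.7) gives

$$|z(t)|\le C_\epsilon\theta\tau^3+\frac C{\epsilon V}\int_{t_k}^t\mu|z|\,ds.$$

Gronwall's inequality yields $|z|\le C_\epsilon\theta\tau^3$. Using (c) and the bound on $z''$, we obtain

$$
|z|/\bar h\le C_\epsilon\theta^{1/2},\qquad|z'|\le C_\epsilon\theta^{1/2}V. \tag{5.11}
$$

So (b) is strict.

Call the impact **complete** if $t_k^*<\sigma'$. We have shown that in this case $\bar w(t_k^*)=-\epsilon V$.

*Transfer of energy.* Let $e(t)=\int_{G_k}(\frac12u^2+\frac12w^2+h)\,dy$. Then $e(t_k)=(\frac12+o(1))\tau^8$. By (2.2) and (5.5),

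$$\big(e+\tfrac12MU_k^2\big)'=p(Y_{k+1})u(Y_{k+1})+p(X_k)\big(U_k-u(X_k)\big)-p(Y_k)U_k.$$

The time integrals of the first two terms are $o(1)\tau^8$. That of the third is $O(\epsilon\tau^8)$, by (5.4). Hence $e+\frac12MU_k^2=(\frac12+O(\epsilon))\tau^8$, and

$$
U_k\le(1+C\epsilon)\tau_k\quad\text{on }[t_k,t_k^*]. \tag{5.12}
$$

Define the energy of the gap in a moving frame by

$$E_k(t)=\int_{G_k}\Big(\tfrac12\big(u-\tfrac34\tau_k\big)^2+\tfrac12w^2+h\Big)dy.$$

If the impact is complete, then (5.9) and (5.11) show that both $e(t_k^*)$ and $E_k(t_k^*)$ equal $(\frac12\epsilon^2+o(1))\tau^8$. Also $U_k\ge-C\theta\tau$ by (5.9). So for a complete impact,

$$
U_k(t_k^*)=(1+O(\epsilon))\tau_k,\qquad E_k(t_k^*)\le\epsilon^2\tau_k^8. \tag{5.13}
$$

### Step 3: an opening gap transmits almost no pressure

After a complete impact, (5.4)–(5.6), (5.13) and $p>0$ give

$$
u(t,X_k)\ge\tfrac78\tau_k\qquad(t_k^*\le t\le\sigma'). \tag{5.14}
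$$

We first extend this to the outermost gap. Put $t_{n-1}^*=t_n$. Then $E_{n-1}(t_n)\le C\nu_n\le\epsilon^2\tau_{n-1}^8$.

In the region $|y|\ge X_{n-1}$ we initially have $h=1$ and $w=O(\theta)$. As long as $\frac12\le h\le2$ and $|w|\le1$ there, the maximum principle gives $p\le8+p(t,X_{n-1})$ in that region. By (5.4), $h$ and $w$ then change by only $O(\tau_n)$, so these bounds persist.

On $[X_{n-1},\frac12]$ it follows that $u_y=O(\tau_n)$, and the mean of $u$ changes by $O(\tau_n)$. Thus $u(t,X_{n-1})=\theta+O(\tau_n)$. So (5.14) also holds for $k=n-1$.

We now claim that, for every $k\ge n-1$ with $t_k^*<\sigma'$,

$$
\int_{t_k^*}^{\sigma'}\big(p(t,X_k)+p(t,Y_{k+1})\big)dt\le8\epsilon^2\tau_k^7. \tag{5.15}
$$

There are finitely many such $k$, and we use downward induction. We first check that $u(t,Y_{k+1})\le\frac58\tau_k$ on $[t_k^*,\sigma']$.

- For $t\le t_{k+1}$, this follows from (5.1).
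- For $t_{k+1}\le t\le t_{k+1}^*$, it follows from (5.6) and (5.12).
- For $t>t_{k+1}^*$, equation (5.5) and the induction hypothesis keep $U_{k+1}\le(1+C\epsilon)\tau_{k+1}$, and (5.6) applies again.

Combining this bound with (5.14) and (2.2), we get

$$E_k'\le-\frac{\tau_k}8\big(p(X_k)+p(Y_{k+1})\big).$$

Since $E_k\ge0$ and $E_k(t_k^*)\le\epsilon^2\tau_k^8$, this proves (5.15). The argument needs no pointwise control inside the gap after the impact.

If $t_n\le t_k<\sigma'$, then (5.15) with index $k-1$ gives

$$\int_{t_k}^{\sigma'}p(t,Y_k)\,dt\le2^{10}\epsilon^2\tau_k^7<\epsilon\tau_k^7.$$

The first inequality in (5.4) is also strict, by (5.15) with index $n-1$. Hence $\sigma'=\sigma$.

### Step 4: strict admissibility

Consider a period $[t_k,t_{k+1}]$. If $k<n$ or $t_k\ge\sigma$, then $P_{\sigma,v}=P_0$ on it, and there is nothing to prove.

Otherwise let $y\le Y_{k+1}$. By (5.3), (5.10), (5.12) and (5.15),

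$$\int_{t_k}^{t_k^*}p(t,y)\,dt\le(1+C\epsilon)\tau_k^7,\qquad\int_{t_k^*}^{\min(\sigma,t_{k+1})}p(t,y)\,dt\le9\epsilon^2\tau_k^7.$$

The reference pressure adds at most $(1+o(1))\tau_k^7$ on $J_k$, and $o(1)\tau_k^7$ on the rest of the period. So both upper bounds in (3.1) are strict.

If the impact is complete, the first integral is at least $(1-C\epsilon)\tau_k^7$, by (5.10) and (5.13). If it is not, then $\sigma=t_k^*$ lies before $J_k^+$, and the reference pulse contributes $\tau_k^7$. In both cases the lower bound is strict. ∎

## 6. The data are uniformly smooth

We prove Proposition 6. Write $P=P_{\sigma,v}$, and extend all functions evenly in $y$.

If $v$ is $C^r$, then $y\mapsto P(\cdot,y)\in L^1$ is $C^{r+2}$ by Lemma 1. Hence $v=\Psi[P]$ is $C^{r+2}$. This holds across $y=0$ as well, because a single boundary value problem is used on $[-Y_N,Y_N]$. So $v$ is smooth.

For the uniform bounds we work separately on each wall, drop and seam, up to the terminal time of its trajectory $H$. Call a function $f(t,y)$ **tame** if $|f|\le F|t|^{-m}$. Call it **integrably tame** if $\int_{t_L}^t|f|\,ds\le F|t|^{-m}$. In both cases $F$ and $m$ must be independent of $y$, of the piece, of $N$ and of the fixed point. The product of a tame function and an integrably tame one is integrably tame.

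We prove by induction on $r$ that

$$
\partial_y^rP\ \text{ is integrably tame},\qquad \partial_y^rH\ \text{ and }\ \partial_y^rH_t\ \text{ are tame}. \tag{6.1}
$$

For $r=0$ this follows from (3.1) and Proposition 4. The function $1/H$ is also tame, since $H\ge|t|^3/10$. Let $r\ge1$ and assume (6.1) for all lower orders.

*The pressure.* Outside $[t_n,\sigma]$, $P$ does not depend on $y$, so consider times in this interval. For $r=1$, let $t\in[t_k,t_{k+1}]$ and $y\le Y_{k+1}$. Lemma 2 and Step 1 of Section 5 give

$$|p_y|\le\int_0^{Y_{k+1}}(ph^{-4}+S)\,dy\le C\tau_k^{-6}p(t,0)+C\tau_k^{-9}.$$

So $P_y$ is integrably tame. For $r\ge2$, differentiate the identity

$$p_{yy}=pH^{-4}-H^{-2}-2H_t^2H^{-3}$$

$r-2$ times. The result is affine in the lower derivatives of $p$, with tame coefficients. So $\partial_y^rP$ is integrably tame.

*The trajectories.* The function $z=\partial_y^rH$ satisfies $z''+2PH^{-3}z=f$ and $z(t_L)=0$. Each term of $f$ is a derivative of $P$ of order at most $r$, multiplied by a polynomial in $1/H$ and lower derivatives of $H$. So $f$ is integrably tame.

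On a wall or a drop, the terminal value of $z$ is zero. Proposition 4(iii) then gives (6.1) on all walls and drops.

On a seam of index $k$, the terminal value is $\tau_{k-L}^3\partial_y^r\xi$. By the bounds just proved and the construction of $\xi$, it is at most $F\tau_k^{-m}$, with $F,m$ independent of $k$ and $N$. Here we use that the rescaling factor $\nu_k^{-r}$ is a fixed power of $\tau_k^{-1}$. Proposition 4(iii) gives (6.1) on the seams too.

This completes the induction. Evaluating (6.1) at $t=t_L$ bounds $\partial_y^rv=\partial_y^rH_t(t_L,\cdot)$. ∎

## 7. Proof of the Theorem

We use the homotopy invariance of the Leray–Schauder degree [11; 4, Ch. 2] in the following form. Let $\mathcal O$ be a bounded, relatively open subset of the product of a compact interval and a Banach space. Let $\Phi$ be continuous and compact on $\overline{\mathcal O}$, with no fixed point on the relative boundary. Then the degree of $I-\Phi(\sigma,\cdot)$ on the slice $\mathcal O_\sigma$ is independent of $\sigma$.

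**Reaching depth $\eta_N$.** At $\sigma=t_n$, the map $\Phi$ is the constant $\Psi[P_0]$. This point lies in the slice once $\eta_N<\nu_n^{1/2}$, so the degree is $1$.

At $\sigma=t_{N-L}$ there is no fixed point. Indeed $0\in A_N$, so Proposition 4(i) would give $h(t_{N-L},0)\le2.5\,\tau_{N-L}^3<\eta_N$. The degree there is $0$.

Hence there is a fixed point $(\sigma_N,v_N)\in\overline{\mathcal O}\setminus\mathcal O$. It satisfies $\|v_N\|_\infty<\frac12$, and its pressure is strictly admissible by Proposition 5. The only condition that can fail is the one on the depth. Therefore

$$
\min_{t_n\le t\le\sigma_N}\ \min_y h=\eta_N. \tag{7.1}
$$

**Passing to the limit.** Keep $\kappa,\epsilon,L$ fixed and let $N\to\infty$. By Proposition 6, a subsequence of $v_N$ converges in $C^\infty$. The corresponding data converge to smooth even data with $h\ge\nu_n^{1/2}$. On the line, these data equal the rest state for $|y|\ge1$.

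Their energy is $O(\theta^2)$. Indeed $|u|\le C\theta$ everywhere. The terms $w^2$, $h$ and $h^{-1}$ contribute $O(\tau_n^3)$ on $[0,X_{n-1}]$, by Step 1 of Section 5 and the choice of data on $G_{n-1}$. Beyond $X_{n-1}$ we have $h=1$ and $w=O(\theta)$.

Suppose the solution with the limiting data existed on $[t_n,0]$. Its depth would have a positive minimum there. By continuous dependence, the solutions generated by $v_N$ would have a common positive lower bound for large $N$ in the subsequence. This contradicts (7.1), since $\eta_N\to0$.

So the maximal time $T_*$ satisfies $T_*\le0$. The lifespan is at most $\tau_n$. Both it and the energy tend to zero as $L\to\infty$.

**The dry point.** By Lemma 1(b), there are $t^{(l)}\uparrow T_*$ and $y_l$ with $h(t^{(l)},y_l)\to0$. Since $w_t\ge-1$, we have $w\ge-2$ everywhere, and on the line $h\ge\frac12$ for $|y|\ge1$. So we may assume $y_l\to y_*$. For $t<T_*$ and large $l$,

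$$h(t,y_l)\le h(t^{(l)},y_l)+2(t^{(l)}-t).$$

In the limit, $h(t,y_*)\le2(T_*-t)$. Along this particle $u_x=-\frac d{dt}\log h$, so $\int^{T_*}\|u_x\|_{L^\infty}dt=\infty$.

Returning to Eulerian variables and shifting the initial time to zero gives the statement on the line. The solution is the unique one with its data, by [9].

The same construction on $\mathbb R/2\mathbb Z$ gives a periodic solution. The symmetry $(t,x,h,u)\mapsto(\lambda t,\lambda^2x,\lambda^2h,\lambda u)$ of (SGN) adjusts its period to any prescribed value. ∎

**Remark.** The proof does not locate the first dry point. It may occur where the cascade accumulates, or earlier in one of the opened gaps. The theorem holds in either case.
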